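\documentclass[leqno,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,slashed,esint}
\usepackage[colorlinks,hypertexnames=false]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{step}{Step}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem*{conventions}{Conventions}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\sH}{\mathscr{H}}
\newcommand{\sR}{\mathscr{R}}
\newcommand{\slD}{\slashed{D}}
\newcommand{\slS}{\slashed{S}}
\newcommand{\scN}{{\normalfont\textsc{n}}}
\newcommand{\scD}{{\normalfont\textsc{d}}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\ri}{\mathrm{i}}
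\newcommand{\rd}{\mathrm{d}}
\newcommand{\del}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\hol}{\mathrm{hol}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\qandq}{\quad\text{and}\quad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}

\title{Curvature bounds and compactness for the Seiberg--Witten equation with multiple spinors in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove an a priori $L^1$--bound on the curvature of solutions of the Seiberg--Witten equation with any number of spinors on a closed three--manifold. A degenerating sequence of solutions subconverges smoothly outside a rectifiable set of finite length, and its curvature concentrates to an integer multiplicity current on that set. For two spinors we also find the optimal H\"older exponent in the compactness theorem of Haydys and Walpuski.
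\end{abstract}

\section{Introduction}

Let $(M,g)$ be a closed, connected, oriented Riemannian three--manifold with a spin structure and spinor bundle $\slS$. Let $E$ be an $\mathrm{SU}(n)$--bundle over $M$ with a connection $B$. Given a $\mathrm{U}(1)$--bundle $\sL$, the \emph{Seiberg--Witten equation with $n$ spinors} for a connection $A$ on $\sL$ and a section $\Psi$ of $\Hom(E,\slS\otimes\sL)$ is
\begin{equation}\label{Eq_SW}
  \slD_{A\otimes B}\Psi=0 \qandq F_A=\mu(\Psi):=\Psi\Psi^*-\tfrac12|\Psi|^2\,\mathrm{id}.
\end{equation}
Two--forms act on $\slS$ by $e^j\wedge e^k\mapsto\epsilon_{jkl}\gamma(e^l)$. For $n\geq2$ there is no a priori bound on $\Psi$. If $\Psi\neq0$, then multiplying it by $\eps:=\|\Psi\|_{L^2}^{-1}$ turns \eqref{Eq_SW} into
\begin{equation}\label{Eq_nSW}
  \|\Psi\|_{L^2}=1,\quad \slD_{A\otimes B}\Psi=0 \qandq \eps^2F_A=\mu(\Psi).
\end{equation}

Haydys and Walpuski \cite[Theorem 1.5]{HW}, who write $\eps=\tan(\alpha)$, proved that a sequence of solutions of \eqref{Eq_nSW} can degenerate only if $\eps_i\to0$ along a subsequence. In that case a further subsequence of $(A_i,\Psi_i)$ converges weakly in $W^{1,2}_\loc\times W^{2,2}_\loc$, up to gauge transformations, outside a closed nowhere-dense set $Z$. Moreover, $|\Psi_i|$ converges in $C^{0,\gamma}$ for some $\gamma>0$. Their theorem gives no control of the curvature near $Z$. Our first result provides it.

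\begin{theorem}\label{Thm_A}
There is a constant $c>0$, independent of $\sL$, such that every solution of \eqref{Eq_SW} satisfies
\[
  \int_{B_r(x)}|F_A|\leq cr \quad\text{for all } x\in M \text{ and } r>0.
\]
In particular, up to isomorphism only finitely many $\sL$ admit a solution of \eqref{Eq_SW}.
\end{theorem}

The main result of this article is the following compactness theorem.

\begin{theorem}\label{Thm_B}
Let $(A_i,\Psi_i,\eps_i)$ be a sequence of solutions of \eqref{Eq_nSW} with $\eps_i>0$ and $\eps_i\to0$. Then a subsequence has the following properties:
\begin{enumerate}
\item[(1)] There are a closed set $Z\subset M$ and a smooth solution $(A,\Psi,0)$ of \eqref{Eq_nSW} over $M\setminus Z$ such that, up to gauge transformations, $(A_i,\Psi_i)$ converges to $(A,\Psi)$ in $C^\infty_\loc(M\setminus Z)$. The function $|\Psi|$ extends continuously to $M$, and $Z=|\Psi|^{-1}(0)$.
\item[(2)] $Z$ is $1$--rectifiable. For all $x\in M$ and $r>0$,
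\[
  \sH^1(Z\cap B_r(x))\leq cr \qandq \vol\{y\in M: d(y,Z)<r\}\leq cr^2,
\]
with $c$ independent of $\sL$ and of the sequence.
\item[(3)] $F_A\in L^1(M\setminus Z)$. There are a bounded Borel function $\theta\colon Z\to\Z$ and a Borel unit tangent field $\mathbf t$ of $Z$ such that, for every continuous $1$--form $a$ on $M$,
\[
  \lim_{i\to\infty}\frac{\ri}{\pi}\int_M F_{A_i}\wedge a
  =\frac{\ri}{\pi}\int_{M\setminus Z}F_A\wedge a+\int_Z\theta\,a(\mathbf t)\,\rd\sH^1 .
\]
\item[(4)] $|\Psi_i|$ converges to $|\Psi|$ in $C^{0,\gamma}(M)$ for every $\gamma<\frac12$ if $n=2$, and for every $\gamma\leq\sqrt2-1$ if $n\geq3$.
\end{enumerate}
\end{theorem}

If $n=2$, then $A$ is flat \cite[Appendix A]{HW}. In this case the current $(Z,\theta,\mathbf t)$ is an integral cycle whose real homology class is Poincar\'e dual to $c_1(\sL^2)$.

\begin{remark}
Walpuski and Zhang \cite{WZ} extended \cite{HW} to other equations, with the same mode of convergence. For $n=2$, part (1) is due to Parker \cite{Par}, whose method does not apply to $n\geq3$ \cite[Remark 1.6]{Par}.

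Also for $n=2$, Taubes \cite{Tau14} proved that $\dim Z\leq1$, and Zhang \cite{Zha} proved that $Z$ is rectifiable with finite Minkowski content. See \cite{LPZ} for smoothness near points of frequency $\frac12$. These results concern harmonic $\Z_2$ spinors in a Clifford bundle which is smooth across $Z$. For $n\geq3$ the bundle constructed in \cite[Appendix A]{HW} is defined only over $M\setminus Z$, so they do not apply as stated. Even for $n=2$ they are estimates for the limit, whereas Theorem~\ref{Thm_A} requires estimates which are uniform in $\eps$.
\end{remark}

\begin{remark}
Haydys \cite{Hay} attached multiplicities to the tangent cones of $Z$ by topological means, guided by the expectation that the curvature forms a $\delta$--function along $Z$. Part (3) confirms this expectation. The limit of the curvature was previously computed using the Kazdan--Warner equation, by Doan \cite{Doa18,Doa19} on $S^1\times\Sigma$ and by Thakar \cite{Tha} on K\"ahler surfaces.
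\end{remark}

\begin{remark}
Theorem~\ref{Thm_A} is sharp, and so is (4) for $n=2$. Let $\sigma$ be a holomorphic $1$--form with a simple zero on a closed Riemann surface $\Sigma$. Take $M=S^1\times\Sigma$, $\sL=K_\Sigma^{1/2}$, and $E$ and $B$ trivial of rank two. For each $t>0$, solving a Kazdan--Warner equation gives a solution of \eqref{Eq_SW} with $|\det\Psi|=t|\sigma|$; see \cite{BW,Doa19}.

As $t\to\infty$ these solutions degenerate, and in the limit $|\Psi|^2=2|\det\Psi|$ is a multiple of $|\sigma|$. Thus $|\Psi|$ is not a $C^{0,1/2}$--limit of Lipschitz functions. Since $A$ is flat and $c_1(\sL)$ is not torsion, the current in (3) is non-zero. Hence there is no $L^p$--bound on the curvature for any $p>1$, and the power of $r$ in Theorem~\ref{Thm_A} cannot be raised. Appending zero spinors gives the same conclusions for $n\geq3$.

We do not know whether (4) holds for all $\gamma<\frac12$ if $n\geq3$; see Remark~\ref{Rmk_Open}.
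\end{remark}

\paragraph{Outline of the proofs}
We use a frequency function $\scN_x(r)$ to define a critical radius $\rho(x)$, below which all derivatives of a solution are bounded uniformly in $\eps$. Adapting the methods of Naber and Valtorta \cite{NV} and of De Lellis, Marchese, Spadaro and Valtorta \cite{DMSV}, we show that the set where $\rho$ is small is one--dimensional, again uniformly in $\eps$.

Since $|F_A|\lesssim\rho^{-2}$, this bounds the contribution of each dyadic value of $\rho$ to $\int|F_A|$, and so misses Theorem~\ref{Thm_A} by a logarithm. To remove the logarithm we show that $F_A$ is, up to summable errors, \emph{quadratic} in one component $\xi$ of $\nabla\Psi$. The square of $\xi$ is controlled by the increments of $\scN$, and these telescope. Finally, (4) is reduced to an eigenvalue estimate on $S^2$, which is proved in Appendix~\ref{App_Cones}.

\begin{conventions}
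The notation $x\lesssim y$ means $x\leq cy$ with $c>0$ depending only on the geometry of $M$, $E$ and $B$, and on any parameters shown as subscripts. In particular, $c$ never depends on $\sL$ or $\eps$. We write $x\sim y$ if $x\lesssim y\lesssim x$, and $y=O(x)$ if $|y|\lesssim x$. The Laplacian is $\Delta=\rd^*\rd$.

Unless stated otherwise, $(A,\Psi,\eps)$ is a smooth solution of \eqref{Eq_nSW} with $\eps>0$, and radii are bounded by a small constant depending only on the geometry. To \emph{rescale} means to replace $(g,\Psi,\eps)$ by $(r^{-2}g,\Psi/a,\eps/(ra))$. This preserves the last two equations in \eqref{Eq_nSW}. After rescaling, the frequency and the critical radius are those of the original solution, expressed in the new unit of length.
\end{conventions}

\section{Consequences of the Weitzenb\"ock formula}

We write $\nabla$ for all covariant derivatives and $\ip\cdot\cdot$ for real inner products. Indices refer to a positive orthonormal frame and are summed when repeated; thus $\gamma_j\gamma_k=-g_{jk}+\epsilon_{jkl}\gamma_l$. Define real $1$--forms $b$ and $m(\Psi)$ by
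\[
  F_A=\ri*b \qandq m_l(\Psi):=\tfrac12\ip{\ri\gamma_l\Psi}{\Psi}.
\]
Then $\mu(\Psi)=\ri\gamma(m(\Psi))$. The curvature equation and the Weitzenb\"ock formula read
\begin{equation}\label{Eq_Weitzenbock}
  \eps^2b=m(\Psi) \qandq \nabla^*\nabla\Psi+\ri\gamma(b)\Psi+\sR\Psi=0,
\end{equation}
where the endomorphism $\sR$ depends only on $g$ and $B$.

It is useful to combine $\nabla\Psi$ and $b$ into one object. For a tangent vector $v$ set
\[
  U:=(\Psi,0) \qandq W_v:=(\nabla_v\Psi,\;\eps\,v\times b),
\]
and define
\[
  u:=|\Psi|^2,\quad \fe:=|W|^2=|\nabla\Psi|^2+2\eps^2|b|^2 \qandq T_{jk}:=2\ip{W_j}{W_k}-\fe\,g_{jk}.
\]
Note that $\del_vu=2\ip{U}{W_v}$. The Dirac equation implies that, for every orthonormal pair $v,w$,
\begin{equation}\label{Eq_TwoDirections}
  \fe\leq3\bigl(|W_v|^2+|W_w|^2\bigr).
\end{equation}

\begin{prop}
The following hold:
\begin{gather}
  \tfrac12\Delta u+\fe=O(u), \label{Eq_DeltaU}\\
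  \eps^2*\rd b=\ip{\ri\nabla\Psi}{\Psi}, \label{Eq_Maxwell}\\
  \eps^2\nabla^*\nabla b+ub=-2\sum\nolimits_k m(\nabla_k\Psi)-\ip{\ri\gamma(\cdot)\sR\Psi}{\Psi}, \label{Eq_DeltaB}\\
  \nabla_jT_{jk}=O(|\Psi||\nabla\Psi|), \label{Eq_Stress}\\
  \Delta(\fe+u)\lesssim(\fe+u)^2/u \quad\text{wherever } u>0. \label{Eq_Bochner}
\end{gather}
\end{prop}

\begin{proof}
Pairing the Weitzenb\"ock formula with $\Psi$ gives \eqref{Eq_DeltaU}. Differentiating $\eps^2b=m(\Psi)$ gives
\begin{equation}\label{Eq_NablaB}
  \eps^2\nabla_kb_l=\ip{\ri\gamma_l\nabla_k\Psi}{\Psi}.
\end{equation}
By the Dirac equation $\epsilon_{jkl}\gamma_l\nabla_k\Psi=\nabla_j\Psi$, and \eqref{Eq_Maxwell} follows. Differentiating once more and using \eqref{Eq_Weitzenbock} and $\ip{\gamma_l\gamma(b)\Psi}{\Psi}=-ub_l$ gives \eqref{Eq_DeltaB}.

We have $T_{jk}=2\ip{\nabla_j\Psi}{\nabla_k\Psi}-|\nabla\Psi|^2g_{jk}-2\eps^2b_jb_k$ and $\rd^*b=0$. Therefore, up to $O(|\Psi||\nabla\Psi|)$,
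\begin{align*}
  \nabla_jT_{jk}
  &=2\ip{\ri\gamma(b)\Psi}{\nabla_k\Psi}+2\epsilon_{jkl}b_l\ip{\nabla_j\Psi}{\ri\Psi}-2\eps^2b_l\nabla_lb_k\\
  &=2\eps^2b_l\bigl(\nabla_kb_l-\epsilon_{jkl}(*\rd b)_j-\nabla_lb_k\bigr)=0.
\end{align*}

Finally, commuting derivatives in \eqref{Eq_Weitzenbock} yields
\[
  \nabla^*\nabla\nabla_k\Psi=-\ri\gamma(\nabla_kb)\Psi+\ri(*\rd b)_k\Psi+O\bigl((1+|b|)|\nabla\Psi|+|\Psi|\bigr).
\]
By \eqref{Eq_NablaB} and \eqref{Eq_Maxwell}, the first two terms pair with $\nabla_k\Psi$ to give $-\eps^2|\nabla b|^2-\eps^2|\rd b|^2\leq0$. Together with \eqref{Eq_DeltaU} and \eqref{Eq_DeltaB} this shows
\[
  \Delta(\fe+u)\leq c(1+|b|)(|\nabla\Psi|^2+u)-4u|b|^2.
\]
Maximising the right-hand side over $|b|$ proves \eqref{Eq_Bochner}.
\end{proof}

\section{A monotone frequency function}

The frequency function is due to Almgren \cite{Alm} and was brought into gauge theory by Taubes \cite{Tau13}. As in \cite{DMSV} we use a version without boundary integrals. Set $d_x:=d(x,\cdot)$ and $X=X_x:=\frac12\nabla d_x^2$.

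\begin{definition}
Set
\[
  h_x(r):=\frac1{r^3}\int_{B_r(x)}u \qandq H_x(r):=\frac1{2r^3}\int_{B_r(x)}(r^2-d_x^2)\,\fe .
\]
The \emph{frequency} and its derivative with respect to $\log r$ are
\[
  \scN_x(r):=\frac{H_x(r)}{h_x(r)}+r \qandq \delta_x(r):=r\,\scN_x'(r).
\]
\end{definition}

By unique continuation for the Dirac operator, $h_x(r)>0$. The summand $r$ absorbs the error terms and makes $\scN_x$ strictly increasing.

\begin{prop}\label{Prop_Frequency}
There are constants $r_0,\Lambda>0$ such that $h_x(r_0)\sim1$ and, for $0<s\leq r\leq r_0$, we have $\scN_x(r)\leq\Lambda$ and
\begin{gather}
  \delta_x(r)\geq\frac r2+\frac{\int_{B_r(x)}|W_X-\scN_x(r)U|^2}{\int_{B_r(x)}u}, \label{Eq_Monotone}\\
  h_x(r)=\exp\Bigl(O(r)+2\int_s^r\scN_x(t)\,\frac{\rd t}t\Bigr)h_x(s). \label{Eq_Growth}
\end{gather}
\end{prop}

\begin{proof}
Fix $r_1$ less than the injectivity radius and let $r\leq r_1$. Integrals are over $B_r(x)$, where $\nabla X=g+O(r^2)$. Set $N:=H/h$.

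Integrating \eqref{Eq_DeltaU} against $r^2-d_x^2$, and applying the divergence theorem to $uX$, we obtain
\begin{equation}\label{Eq_hDerivative}
  H=r^{-3}\int\ip{U}{W_X}+O(r^2h) \qandq rh'=2H+O(r^2h).
\end{equation}
This implies \eqref{Eq_Growth}. Integrate \eqref{Eq_Stress} against $(r^2-d_x^2)X$. Since $\tr T=-\fe$ and $r|\Psi||\nabla\Psi|\leq r^2\fe+u$, the result is
\[
  \int\bigl(2d_x^2-(r^2-d_x^2)\bigr)\fe=4\int|W_X|^2+O\bigl(r^5(H+h)\bigr).
\]
The left-hand side equals $2r^4H'$. Combining this with \eqref{Eq_hDerivative} gives
\begin{equation}\label{Eq_NDerivative}
  rN'=\frac{2\int|W_X-NU|^2}{\int u}+O\bigl(r^2(1+N)\bigr).
\end{equation}
In particular, $e^{cr^2}(1+N)$ is increasing.

By \eqref{Eq_DeltaU}, $\int_M\fe\lesssim1$. Suppose that $h_x(r_1)\geq a>0$. Then $N\lesssim_a1$ on $(0,r_1]$, and so $h_x(r_1/2)\gtrsim_a1$. Hence $h_y(r_1)\gtrsim_a1$ for all $y\in B_{r_1/2}(x)$. Since $\int_Mu=1$, some point has $h_x(r_1)\gtrsim1$. Since $M$ is connected, a bounded number of such steps shows that every point does. Therefore $N\lesssim1$ everywhere. For small $r_0$, \eqref{Eq_Monotone} now follows from \eqref{Eq_NDerivative}, and $h_x(r_0)\sim1$ from \eqref{Eq_Growth}.
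\end{proof}

The following consequences will be used frequently, often without comment.

\begin{cor}\label{Cor_Doubling}
If $d(x,y)\leq Lr$ and $r/L\leq s\leq Lr$, then $h_y(r)\sim_Lh_x(s)$. Moreover, $r^2\int_{B_r(x)}\fe\lesssim\int_{B_r(x)}u$. If $d(x,y)+r\leq s/2\leq50r$, then $\scN_y(r)\lesssim\scN_x(s)$.
\end{cor}

\begin{proof}
The first assertion follows from \eqref{Eq_Growth}, $\scN\leq\Lambda$ and inclusions of balls. The second then follows from $H_x(2r)\leq\Lambda h_x(2r)$, and the third from $H_y(r)\lesssim H_x(s)$.
\end{proof}

\section{\texorpdfstring{$\scN$ controls $\Psi$}{N controls Psi} and the curvature}

\begin{definition}
Given $0<\omega\ll r_0$, the \emph{critical radius} is
\[
  \rho(x):=\inf\{r\in(0,r_0]:\scN_x(r)\geq\omega\}\in[0,\omega].
\]
Denote by $\Pi$ the pointwise orthogonal projection of $E$ onto $\ker\Psi$, and set
\[
  \xi_v:=\nabla_v\Psi\circ\Pi \qandq
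  \vartheta_x(r):=\min\Bigl\{\frac{\eps^2}{r^2h_x(r)},\frac{r^2h_x(r)}{\eps^2}\Bigr\}.
\]
\end{definition}

\begin{prop}\label{Prop_Regularity}
If $\omega$ is sufficiently small, then at every point $x$ with $\rho=\rho(x)>0$
\begin{gather}
  \fe\lesssim\rho^{-2}u \qandq u\sim h_x(r)\ \text{ for all } r\leq\rho, \label{Eq_Pointwise}\\
  |\nabla^k\Psi|\lesssim_k\rho^{-k}|\Psi| \qandq |\nabla^kF_A|\lesssim_k\rho^{-2-k}\ \text{ for all }k\geq0, \label{Eq_Higher}\\
  |F_A|\lesssim|\xi|^2/u+\rho^{-2}\vartheta_x(\rho)+1. \label{Eq_Quadratic}
\end{gather}
\end{prop}

\begin{proof}
The proof has four steps. The first follows the usual route to $\eps$--regularity for harmonic maps and their penalisations \cite{Sch,CS}.

\setcounter{step}{0}
\begin{step}
On $B_{\rho/8}(x)$ we have $\fe\lesssim\rho^{-2}u$ and $u\sim u(x)$. In particular, \eqref{Eq_Pointwise} holds.
\end{step}

Set $r:=\rho/4$. By Corollary~\ref{Cor_Doubling}, $\scN_y(s)\leq c\omega$ for $y\in\bar B_r(x)$ and $s\leq r$. At a zero $y$ of $\Psi$, the function $h_y(s)$ vanishes at least like $s^2$. By \eqref{Eq_Growth} this is impossible if $c\omega<1$. Hence $f:=(\fe+u)/u$ is continuous on $\bar B_r(x)$.

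Let $y$ maximise $(r-d_x)^2f$ on $\bar B_r(x)$, and suppose that the maximum exceeds $4$. Then $s:=f(y)^{-1/2}<\frac12(r-d_x(y))$, and $f\leq4s^{-2}$ on $B_s(y)$. Since $|\rd\log u|\leq2f^{1/2}$, we have $u\sim u(y)$ on this ball. By \eqref{Eq_Bochner}, $\Delta(\fe+u)\lesssim s^{-2}(\fe+u)$ there. The mean value inequality gives
\[
  s^{-2}u(y)=(\fe+u)(y)\lesssim s^{-3}\int_{B_{s/2}(y)}(\fe+u)\lesssim s^{-2}\scN_y(s)h_y(s)\lesssim\omega s^{-2}u(y).
\]
This is absurd for small $\omega$. Therefore $f\leq16r^{-2}$ on $B_{r/2}(x)$, which proves the assertion.

\medskip
For the remaining steps, rescale so that $B_{\rho/8}(x)$ becomes a unit ball $B_1$ and $u(x)=1$. Then $u\sim1$ and $|\nabla\Psi|+\eps|b|\lesssim1$ on $B_1$. Moreover, $\sR=O(\rho^2)$ and $\vartheta_x(\rho)\sim\min\{\eps^2,\eps^{-2}\}$, where $\rho$ retains its original value.

\begin{step}
$|b|\lesssim1$ on $B_{3/4}$.
\end{step}

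By \eqref{Eq_DeltaB}, $\eps^2\Delta|b|^2+c^{-1}|b|^2\leq c$. Let $\chi$ be a cut-off function supported in $B_1$ and equal to one on $B_{3/4}$. At a positive maximum of $\chi^2|b|^2$ we have $\chi^2\Delta|b|^2\geq-c|b|^2$. Hence, at that point, $\chi^2|b|^2\lesssim1+\eps^2|b|^2\lesssim1$.

\begin{step}
Proof of \eqref{Eq_Higher}.
\end{step}

Put $A$ in Coulomb gauge on $B_{3/4}$. We show by induction that $b$ is bounded in $W^{k,2}$ for each $k$, on a decreasing sequence of balls containing $B_{1/2}$. Assume this for some $k\geq0$. Then $A$ is bounded in the algebra $W^{k+1,2}\cap L^\infty$. By the Dirac equation, $\Psi$ is bounded in $W^{k+2,2}\cap W^{1,\infty}$. It follows that the right-hand side $G$ of \eqref{Eq_DeltaB} is bounded in $W^{k+1,2}$, and that $\eps^2b=m(\Psi)$ is bounded in $W^{k+2,2}$. By interpolation, $\eps b$ is bounded in $W^{k+1,2}$.

Apply $\nabla^{k+1}$ to \eqref{Eq_DeltaB} and integrate against $\chi^2\nabla^{k+1}b$, with $\chi$ a cut-off function. Since $u\gtrsim1$, this gives
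\[
  \|\chi\nabla^{k+1}b\|_{L^2}\lesssim_k\|\eps b\|_{W^{k+1,2}}+\|G\|_{W^{k+1,2}}+\|[\nabla^{k+1},u]b\|_{L^2}.
\]
By the Gagliardo--Nirenberg inequalities, the last term is at most a multiple of $\|\rd u\|_{L^\infty}\|b\|_{W^{k,2}}+\|\rd u\|_{W^{k,2}}\|b\|_{L^\infty}$. This closes the induction, and \eqref{Eq_Higher} follows by Sobolev embedding.

\begin{step}
Proof of \eqref{Eq_Quadratic}.
\end{step}

Since $|b|\lesssim\eps^{-2}$, we can assume $\eps\ll1$. By the previous step and \eqref{Eq_Maxwell}, each of $\mu(\Psi)$, $\nabla\mu(\Psi)$ and $\ip{\ri\nabla\Psi}{\Psi}$ is $O(\eps^2)$ at $x$. In particular, $\Psi\Psi^*=\frac12+O(\eps^2)$.

Set $P_k:=\nabla_k\Psi\circ\Psi^*$. Its trace-free Hermitian part is $\frac12\nabla_k\mu(\Psi)$, and $\operatorname{Im}\tr P_k=-\ip{\ri\nabla_k\Psi}{\Psi}$. Hence $P_k$ lies within $O(\eps^2)$ of $\R\oplus\mathfrak{su}(\slS)$, and $P_kP_k^*$ is a scalar up to $O(\eps^2)$. For each $k$,
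\[
  \nabla_k\Psi(\nabla_k\Psi)^*=P_k(\Psi\Psi^*)^{-1}P_k^*+\xi_k\xi_k^*.
\]
Taking trace-free parts gives $|m(\nabla_k\Psi)|\lesssim|\xi|^2+\eps^2$. Now \eqref{Eq_DeltaB} yields $|b|\lesssim|\xi|^2+\eps^2+\rho^2$ at $x$, which is the rescaled form of \eqref{Eq_Quadratic}.
\end{proof}

From now on $\omega$ is fixed. By \eqref{Eq_Growth} and \eqref{Eq_Pointwise},
\begin{equation}\label{Eq_PsiRho}
  \rho^\Lambda\lesssim|\Psi|\lesssim\rho^\omega .
\end{equation}
This also holds where $\rho=0$, because there $h_x(r)\lesssim r^{2\omega}$ for all $r$.

\section{Comparing base-points}\label{Sec_BasePoints}

In this section and the next two we work in one of finitely many charts, in each of which $g$ is within one percent of the Euclidean metric. Balls, lines and distances are Euclidean, and radii are much smaller than $\omega$. The functions $h$, $\scN$, $\delta$ and $\rho$ keep their meaning. The two estimates below are modelled on those for multi-valued harmonic maps in \cite{DMSV}; see also \cite{Zha}.

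\begin{prop}\label{Prop_TwoPoints}
Let $x_1,x_2\in\bar B_r(x)$. Set $Y_j(y):=y-x_j$ and $\scN_j:=\scN_{x_j}(3r)$. Then
\[
  \int_{B_r(x)}\Bigl(|W_{x_2-x_1}|^2+\sum_{j=1}^2|W_{Y_j}-\scN_jU|^2\Bigr)
  \lesssim\bigl(\delta_{x_1}(3r)+\delta_{x_2}(3r)\bigr)\int_{B_r(x)}u.
\]
\end{prop}

\begin{proof}
Set $\delta:=\delta_{x_1}(3r)+\delta_{x_2}(3r)\geq3r$. Since $Y_j=X_{x_j}+O(r^2)$, the bound on $W_{Y_j}-\scN_jU$ follows from \eqref{Eq_Monotone} and Corollary~\ref{Cor_Doubling}. Since $Y_1-Y_2=x_2-x_1$, it remains to show that $|\scN_1-\scN_2|^2\lesssim\delta$.

Set $L_j:=\del_{Y_j}-2\scN_j$ and $f_j:=L_ju=2\ip{U}{W_{Y_j}-\scN_jU}$. Then $\int_{B_r(x)}|f_j|\lesssim\delta^{1/2}\int_{B_r(x)}u$. Because $[Y_1,Y_2]=Y_1-Y_2$,
\[
  2(\scN_1-\scN_2)u=L_1f_2-L_2f_1-f_1+f_2 .
\]
Multiply this by a cut-off function supported in $B_r(x)$ and equal to one on $B_{r/2}(x)$. Integration by parts gives $|\scN_1-\scN_2|\int_{B_{r/2}(x)}u\lesssim\delta^{1/2}\int_{B_r(x)}u$, and the two integrals are comparable.
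\end{proof}

\begin{prop}\label{Prop_Line}
If $\scN_x(r/2)\geq\omega$, then there is an affine line $L$ such that
\[
  d(y,L)^2\lesssim r^2\delta_y(3r)\quad\text{for all }y\in\bar B_r(x).
\]
\end{prop}

\begin{proof}
Consider the quadratic form $Q(v):=\int_{B_r(x)}|W_v|^2\big/\int_{B_r(x)}u$ on $\R^3$. By \eqref{Eq_TwoDirections} and the hypothesis, the sum of any two of its eigenvalues is $\gtrsim r^{-2}$. Hence so is the middle eigenvalue. Let $x_1$ minimise $y\mapsto\delta_y(3r)$ on $\bar B_r(x)$. Let $L$ be the line through $x_1$ in the direction of an eigenvector for the smallest eigenvalue. By Proposition~\ref{Prop_TwoPoints},
\[
  r^{-2}d(y,L)^2\lesssim Q(y-x_1)\lesssim\delta_y(3r).\qedhere
\]
\end{proof}

\section{A packing estimate}

The purpose of this section is to prove the following.

\begin{prop}\label{Prop_Packing}
There is a constant $K\geq1$ with the following property. If the balls $B_{r_j}(x_j)$ are disjoint, $x_j\in B_R(x)$ and $K\rho(x_j)\leq r_j\leq R$, then $\sum_jr_j\lesssim R$.
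\end{prop}

Applying this to a maximal $2Kr$--separated subset of $\{\rho\leq r\}\cap B_R(x)$ gives the next statement, which is trivial if $Kr>R$.

\begin{cor}\label{Cor_Cover}
For $0<r\leq R$, the set $\{\rho\leq r\}\cap B_R(x)$ can be covered by $O(R/r)$ balls of radius $r$.\qed
\end{cor}

\subsection{Balls with almost constant frequency}

For a measure $\nu$ on $\R^3$ set
\[
  \beta_\nu(x,t)^2:=\inf_L\,t^{-3}\int_{B_t(x)}d(y,L)^2\,\rd\nu(y),
\]
where the infimum is over affine lines. We use the discrete Reifenberg theorem.

\begin{theorem}[{Naber--Valtorta \cite[Theorem 3.4]{NV}}]\label{Thm_NV}
There are absolute constants $\eta_*,c_*>0$ with the following property. Let $B_{r_j}(x_j)\subset\R^3$ be finitely many disjoint balls with $x_j\in B_s(y)$ and $r_j\leq s$. Let $\nu$ be the measure with an atom of mass $r_j$ at each $x_j$. If
\[
  \int_{B_r(z)}\int_0^r\beta_\nu(x,t)^2\,\frac{\rd t}t\,\rd\nu(x)\leq\eta_*r
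  \quad\text{for all } z\in\R^3 \text{ and } r\leq2s,
\]
then $\sum_jr_j\leq c_*s$.
\end{theorem}

\begin{prop}\label{Prop_Pinched}
There are constants $\eta_0,c_0>0$ with the following property. Let $B_{r_j}(x_j)$ be finitely many disjoint balls with $x_j\in B_R(x)$ and $2r_j\leq R$. If
\[
  \scN_{x_j}(2r_j)\geq\omega \qandq \scN_{x_j}(R)-\scN_{x_j}(2r_j)\leq\eta_0
\]
for all $j$, then $\sum_jr_j\leq c_0R$.
\end{prop}

\begin{proof}
Let $\nu_s$ have an atom of mass $r_j$ at each $x_j$ with $r_j\leq s$. We claim that $\nu_s(B_s(y))\leq c_*s$ for all $y$ and all $s\leq R/24$. This suffices, since only $O(1)$ of the balls have $r_j>R/24$.

The claim is trivial for small $s$. By induction it is enough to prove it for $s$, assuming it for all radii up to $s/2$. Cover $B_t(z)$ by balls of radius $t/8$, and treat the $O(1)$ balls with $t/8<r_j\leq t$ separately. This gives
\[
  \nu_t(B_t(z))\lesssim t\quad\text{for all } z \text{ and } t\leq4s.
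\]

Let $\nu$ be the restriction of $\nu_s$ to $B_s(y)$, and let $t\leq2s$. If $B_t(x_j)$ contains no other centre, then $\beta_\nu(x_j,t)=0$. Otherwise, by disjointness, every centre $x_k\in B_t(x_j)$, including $x_j$, has $r_k\leq t$. In that case Proposition~\ref{Prop_Line} with $r=4t$ gives
\[
  \beta_\nu(x_j,t)^2\lesssim t^{-1}\int_{B_t(x_j)}\delta_w(12t)\,\rd\nu_t(w).
\]
Hence, for $r\leq2s$,
\[
  \int_{B_r(z)}\int_0^r\beta_\nu^2\,\frac{\rd t}t\,\rd\nu
  \lesssim\sum_{\substack{x_k\in B_{2r}(z)\\ r_k\leq r}}r_k\int_{r_k}^r\delta_{x_k}(12t)\,\frac{\nu_t(B_t(x_k))}t\,\frac{\rd t}t
  \lesssim\eta_0r.
\]
If $\eta_0$ is small, then Theorem~\ref{Thm_NV} proves the claim.
\end{proof}

\subsection{Two points control a third}

\begin{prop}\label{Prop_Third}
For each $\sigma>0$ there are $\eta>0$ and $K\geq1$ with the following property. Let $\lambda\in\R$ and $s\geq K\rho(x)$. Suppose that $x_1,x_2\in B_s(x)$ satisfy $|x_1-x_2|\geq\sigma s$ and
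\[
  \lambda-\eta\leq\scN_{x_j}(s)\leq\scN_{x_j}(100s)\leq\lambda\quad\text{for }j=1,2.
\]
Then $\scN_x(s)>\lambda-\eta_0$.
\end{prop}

\begin{proof}
Consider a sequence of counterexamples with $\eta\to0$ and $K\to\infty$; we suppress its index. By \eqref{Eq_Monotone}, $s\to0$. Translate and rescale so that $x=0$, $s=1$ and $h_0(1)=1$. Since $|\rd u|\leq2(u\fe)^{1/2}$, Corollary~\ref{Cor_Doubling} bounds $u$ in $W^{1,1}_\loc(\R^3)$.

Along a subsequence the metrics converge to a constant metric, $u\to u^\infty$ in $L^1_\loc$, and $h_y(r)\to h^\infty_y(r)>0$ for all $y$ and $r$. We can also assume that $\lambda$, $x_1$ and $x_2$ converge, and we denote their limits by the same letters. Note that $x_1\neq x_2$.

We can choose $r\in[10,30]$ along the sequence so that $\delta_{x_1}(3r)+\delta_{x_2}(3r)\to0$. By Proposition~\ref{Prop_TwoPoints},
\begin{equation}\label{Eq_Homogeneous}
  \del_{Y_j}u^\infty=2\lambda u^\infty\quad\text{on }B_{10}(0)\text{ for }j=1,2.
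\end{equation}
That is, $u^\infty$ is homogeneous about $x_1$ and about $x_2$ on this ball. Set
\[
  \scD_y(r):=\log_4\bigl(h_y^\infty(2r)/h_y^\infty(r)\bigr).
\]
By \eqref{Eq_Growth}, this function is non-decreasing and bounded, and
\begin{equation}\label{Eq_Index}
  \limsup\scN_y(r)\leq\scD_y(r)\leq\liminf\scN_y(2r).
\end{equation}

We claim that $0$, $x_1$ and $x_2$ are collinear. Let $t>0$ be small. The dilation about $x_j$ by the factor $1-t$ takes $0$ to $tx_j$. Hence $\scD_{tx_j}((1-t)r)=\scD_0(r)$ for $r\leq1$. Since $\scD_0(r)$ has a limit as $r\to0$, it follows that for $y\in\{0,tx_1,tx_2\}$
\[
  \limsup\bigl(\scN_y(12t)-\scN_y(6t)\bigr)\leq\scD_y(12t)-\scD_y(3t)=o(1)\quad\text{as }t\to0.
\]
Thus, far enough along the sequence, there is an $r\in[2t,4t]$ with $\delta_y(3r)=o(1)$ at all three points. Moreover, $\scN_0(r/2)\geq\omega$ because $K\to\infty$. By Proposition~\ref{Prop_Line}, the points $0$, $tx_1$ and $tx_2$ lie within $o(t)$ of a line. Dividing by $t$ and letting $t\to0$ proves the claim.

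Therefore $0$ is an affine combination of $x_1$ and $x_2$. By \eqref{Eq_Homogeneous}, $u^\infty$ is homogeneous of degree $2\lambda$ about $0$ on $B_{10}(0)$. Now \eqref{Eq_Index} gives the contradiction $\lambda=\scD_0(\frac12)\leq\liminf\scN_0(1)\leq\lambda-\eta_0$.
\end{proof}

\subsection{Proof of Proposition~\ref{Prop_Packing}}

As in \cite{NV}, the proof is by induction on the frequency. Set $\sigma:=\min\{\frac1{100},\frac1{4c_0}\}$ and take $\eta$ and $K$ from Proposition~\ref{Prop_Third}. We can assume that the family of balls is finite. Define
\begin{gather*}
  I(y,S,\lambda):=\{j: x_j\in B_S(y),\ r_j\leq S,\ \scN_{x_j}(100S)\leq\lambda\},\\
  P(\lambda):=\sup_{y,\;S\leq R}\ \frac1S\sum_{j\in I(y,S,\lambda)}r_j .
\end{gather*}
Then $P(\lambda)$ is finite, and it vanishes for $\lambda<\omega$. We need to bound $P(\Lambda)$, so it suffices to prove
\begin{equation}\label{Eq_Recursion}
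  P(\lambda)\lesssim1+P(\lambda-\eta).
\end{equation}

Fix $I=I(y,S,\lambda)$. For $j\in I$ let $s_j$ be the smallest $s\in[r_j,S]$ with $\scN_{x_j}(S)-\scN_{x_j}(s)\leq\eta_0$. Pick $j$ with $s_j$ maximal and let $I_j$ be the set of $k\in I$ with $x_k\in B_{s_j}(x_j)$. Remove $I_j$ from $I$ and repeat. This partitions $I$ into sets $I_j$, $j\in J$, with $r_k\leq s_j$ for $k\in I_j$. The balls $B_{s_j/2}(x_j)$, $j\in J$, are disjoint. By Proposition~\ref{Prop_Pinched},
\[
  \sum_{j\in J}s_j\leq2c_0S.
\]

Let $j\in J$. If $s_j=r_j$, then $I_j=\{j\}$ by disjointness. Otherwise $\scN_{x_j}(s_j)\leq\lambda-\eta_0$, and we split $\sum_{k\in I_j}r_k$ into three parts:
\begin{itemize}
\item There are $O(1)$ indices with $r_k>\sigma s_j$. They contribute $O(s_j)$.
\item Consider the remaining indices with $\scN_{x_k}(s_j)\geq\lambda-\eta$. By Proposition~\ref{Prop_Third} their centres have mutual distances less than $\sigma s_j$. They contribute at most $\sigma s_jP(\lambda)$.
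\item All other indices satisfy $\scN_{x_k}(100\sigma s_j)\leq\lambda-\eta$. Their centres lie in $O(1)$ balls of radius $\sigma s_j$, so they contribute $O(s_jP(\lambda-\eta))$.
\end{itemize}
Summing over $j\in J$ and taking the supremum gives
\[
  P(\lambda)\leq2c_0\sigma P(\lambda)+O\bigl(1+P(\lambda-\eta)\bigr).
\]
Since $2c_0\sigma\leq\frac12$, this proves \eqref{Eq_Recursion}.\qed

\section{The curvature is bounded in \texorpdfstring{$L^1$}{L1}}

By \eqref{Eq_PsiRho} and Corollary~\ref{Cor_Cover}, $\{\rho=0\}=\{\Psi=0\}$ is a null set.

\begin{prop}\label{Prop_L1}
For every ball $B_R(x_0)$,
\[
  \int_{B_R(x_0)}\bigl(|F_A|+|\xi|^2/u\bigr)\lesssim R.
\]
\end{prop}

\begin{proof}[Proof of Theorem~\ref{Thm_A}]
If $\Psi=0$, then $F_A=0$. Otherwise the estimate follows from Proposition~\ref{Prop_L1}; for large $r$, cover $M$ by finitely many small balls. For every closed $1$--form $a$ we obtain $|\int_Mc_1(\sL)\wedge a|\lesssim\|a\|_{L^\infty}$. This confines $c_1(\sL)$ to a finite subset of $H^2(M,\Z)$.
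\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop_L1}]
Fix an integer $k_0\geq0$ and set $\mathscr S:=\{2^{-k}R:0\leq k\leq k_0\}$. No constant will depend on $k_0$. Call $B_r(x)$ \emph{admissible} if $x\in B_R(x_0)$, $r\in\mathscr S$ and $K\rho(x)\leq r$.

\setcounter{step}{0}
\begin{step}
There is a measure $\nu$ of total mass $O(R)$ such that $\nu(B_{3r}(x))\geq r$ for every admissible $B_r(x)$, and $\nu(B_t(z))\lesssim t$ for every ball $B_t(z)$.
\end{step}

Start with $\nu=0$ and run through $r\in\mathscr S$ in increasing order. As long as there is an admissible $B_r(x)$ with $\nu(B_{3r}(x))<r$, add to $\nu$ the uniform measure of mass $r$ on $B_r(x)$. The balls used at a given radius are disjoint, so the process ends. The resulting measure satisfies the lower bound and is supported in $\bar B_{2R}(x_0)$. It remains to bound $\nu(B_t(z))$ for $t\leq R$.

The balls of radius $r>t$ contribute $\lesssim\sum_{r\in\mathscr S,\,r>t}t^3r^{-2}\lesssim t$. Now run through the used balls of radius at most $t$ which meet $B_t(z)$, in reverse order of use. Select a ball if it is disjoint from those already selected. Each unselected ball lies in $B_{3r}(x)$ for a selected $B_r(x)$ which was used later. By construction, all earlier balls inside $B_{3r}(x)$ together have mass less than $r$. Thus the contribution of all these balls is at most twice the sum of the selected radii. This is $O(t)$ by Proposition~\ref{Prop_Packing}.

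\begin{step}
For $r\in\mathscr S$ set
\[
  \Omega_r:=\{y\in B_R(x_0):r/2<K\rho(y)\leq r\} \qandq \bar\delta_z(r):=\scN_z(18r)-\scN_z(9r).
\]
If $x\in\Omega_r$, then
\[
  \int_{\Omega_r\cap B_r(x)}|\xi|^2/u\lesssim I:=\int_{B_{3r}(x)}\bar\delta_z(r)\,\rd\nu(z).
\]
\end{step}

The set of $z\in B_{3r}(x)$ with $\bar\delta_z(r)\leq2I/r$ has $\nu$--measure at least $r/2$. By the upper bound on $\nu$, it contains points $x_1,x_2$ with $|x_1-x_2|\gtrsim r$. Choose $r'\in[3r,6r]$ with $\delta_{x_1}(3r')+\delta_{x_2}(3r')\lesssim I/r$. Set $\scN_1:=\scN_{x_1}(3r')$ and
\[
  \mathscr E:=|W_{Y_1}-\scN_1U|+|W_{x_2-x_1}|.
\]
By Proposition~\ref{Prop_TwoPoints}, $\int_{B_r(x)}\mathscr E^2\lesssim Ir^2h_x(r)$. By \eqref{Eq_Pointwise}, on $\Omega_r\cap B_r(x)$ we have $u\sim h_x(r)$ and $r|W|\lesssim|U|$. Hence it suffices to show that $r|\xi|\lesssim\mathscr E$ at every $y\in\Omega_r\cap B_r(x)$.

Write $y-x_1=a(x_2-x_1)+w$ with $w\perp x_2-x_1$. Since $|a|\lesssim1$,
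\[
  |W_w-\scN_1U|\lesssim\mathscr E\quad\text{at }y.
\]
By Corollary~\ref{Cor_Doubling}, $\scN_1\gtrsim\scN_x(r)\geq\omega$. Thus there is a constant $c_1>0$ such that $|w|\leq c_1r$ implies $|W_w|\leq\frac12\scN_1|U|$. In this case $r|\xi|\lesssim|U|\lesssim\mathscr E$.

Suppose instead that $|w|>c_1r$. Since $\Psi\circ\Pi=0$, we have $|\xi_w|\leq|W_w-\scN_1U|$ and $|\xi_{x_2-x_1}|\leq|W_{x_2-x_1}|$. The Dirac equation gives $\gamma_k\xi_k=0$, so $\xi$ is controlled by its restriction to any plane. Therefore $r|\xi|\lesssim|\xi_w|+|\xi_{x_2-x_1}|\lesssim\mathscr E$.

\begin{step}
We prove the proposition.
\end{step}

Let $x\in\Omega_r$. For $y\in\Omega_r\cap B_r(x)$ and $z\in B_{3r}(x)$ we have $\vartheta_y(\rho(y))\sim\vartheta_z(r)$. Since $\nu(B_{3r}(x))\geq r$,
\[
  \int_{\Omega_r\cap B_r(x)}\rho^{-2}\vartheta(\rho)\lesssim\int_{B_{3r}(x)}\vartheta_z(r)\,\rd\nu(z).
\]
Sum this and the previous step over a maximal $r$--separated set of points $x\in\Omega_r$. The balls $B_{3r}(x)$ have bounded overlap. By \eqref{Eq_Quadratic},
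\[
  \int_{\Omega_r}\bigl(|F_A|+|\xi|^2/u\bigr)\lesssim\vol(\Omega_r)+\int\bigl(\bar\delta_z(r)+\vartheta_z(r)\bigr)\,\rd\nu(z).
\]

Now sum over $r\in\mathscr S$. For each $z$ the sum $\sum_r\bar\delta_z(r)$ telescopes and is at most $\Lambda$. By \eqref{Eq_Growth}, $r^2h_z(r)$ at least doubles when $r$ doubles, so $\sum_r\vartheta_z(r)\lesssim1$. Thus the integral over $\bigcup_r\Omega_r$ is $O(R)$. On $\{K\rho>R\}$ the integrand is $O(R^{-2})$ by \eqref{Eq_Higher}. Letting $k_0\to\infty$ completes the proof.
\end{proof}

\section{Smooth convergence on \texorpdfstring{$M\setminus Z$}{M - Z}}\label{Sec_Convergence}

\begin{prop}\label{Prop_Holder}
If $\gamma\in(0,1]$ and $|\Psi|\lesssim_\gamma\rho^\gamma$, then $[|\Psi|]_{C^{0,\gamma}}\lesssim_\gamma1$.
\end{prop}

\begin{proof}
By \eqref{Eq_Higher} and Kato's inequality, $\bigl|\rd|\Psi|^{1/\gamma}\bigr|\lesssim_\gamma|\Psi|^{1/\gamma}/\rho\lesssim_\gamma1$ wherever $\Psi\neq0$. Hence $|\Psi|^{1/\gamma}$ has bounded Lipschitz constant.
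\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm_B}\,(1)]
By \eqref{Eq_PsiRho}, Proposition~\ref{Prop_Holder} applies with $\gamma=\omega$. Thus a subsequence of $|\Psi_i|$ converges uniformly. Let $Z$ be the zero set of the limit. By \eqref{Eq_PsiRho} again,
\begin{equation}\label{Eq_RhoOnZ}
  \sup_Z\rho_i\to0,
\end{equation}
while on each compact subset of $M\setminus Z$ the $\rho_i$ are eventually bounded away from zero. There \eqref{Eq_Higher} bounds all covariant derivatives of $\Psi_i$ and $F_{A_i}$. Hence a subsequence converges smoothly in local Coulomb gauges, and these gauges can be patched as in \cite[Section 4.4.2]{DK}. The limit solves \eqref{Eq_nSW} with $\eps=0$.
\end{proof}

On $M\setminus Z$ the limit satisfies $\Psi\Psi^*=\frac12u>0$. Hence $\Psi$ is surjective, and the projections $\Pi$ converge along the sequence. By Fatou's lemma and Proposition~\ref{Prop_L1}, the limit satisfies
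\begin{equation}\label{Eq_LimitL1}
  \int_{M\setminus Z}\bigl(|F_A|+|\xi|^2/u\bigr)<\infty.
\end{equation}

\section{\texorpdfstring{$Z$}{Z} carries a rectifiable current}

We use the following criterion.

\begin{theorem}[Azzam--Tolsa \cite{AT}]\label{Thm_AT}
Let $S\subset\R^3$ be a Borel set with $\sH^1(S)<\infty$, and set $\nu:=\sH^1|_S$. If $\int_0^1\beta_\nu(x,t)^2\,\rd t/t<\infty$ for $\nu$--almost every $x$, then $S$ is $1$--rectifiable.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{Thm_B}\,(2)]
By \eqref{Eq_RhoOnZ} and Corollary~\ref{Cor_Cover}, $Z\cap B_R(x_0)$ can be covered by $O(R/r)$ balls of radius $r$, for every $r\leq R$. This gives both estimates.

In a chart, let $\nu$ be the restriction of $\sH^1$ to $Z\cap B_R(x_0)$. Fix $t_0>0$ and choose $i$ with $\sup_Z\rho_i\leq t_0/2$. Proposition~\ref{Prop_Line}, applied to the $i$--th solution, gives
\[
  \beta_\nu(x,t)^2\lesssim t^{-1}\int_{B_t(x)}\delta_y(3t)\,\rd\nu(y)\quad\text{for }x\in Z\text{ and }t\in[t_0,R].
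\]
Since $\nu(B_t(y))\lesssim t$, Fubini's theorem yields
\[
  \int\int_{t_0}^R\beta_\nu(x,t)^2\,\frac{\rd t}t\,\rd\nu(x)\lesssim\int\int_{t_0}^R\delta_y(3t)\,\frac{\rd t}t\,\rd\nu(y)\lesssim\Lambda R.
\]
Let $t_0\to0$ and apply Theorem~\ref{Thm_AT}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm_B}\,(3)]
By Theorem~\ref{Thm_A}, along a subsequence the measures $|b_i|\,\vol$ converge weakly to a measure $\kappa$ with $\kappa(B_r(x))\lesssim r$. This bound implies $\kappa|_Z\lesssim\sH^1|_Z$. Outside $Z$ we have $\kappa=|b|\,\vol$. Hence, along a further subsequence,
\begin{equation}\label{Eq_WeakLimit}
  b_i\,\vol\rightharpoonup b\,\vol+v\,\sH^1|_Z
\end{equation}
for a bounded Borel vector field $v$ along $Z$. We will show that $v$ is tangent to $Z$ and $|v|\in\pi\Z$ almost everywhere. Then (3) holds with $\theta\mathbf t=-v/\pi$.

By (2) and \eqref{Eq_LimitL1}, $\sH^1$--almost every $x\in Z$ has the following properties; see \cite[Section 11]{Sim} and \cite[Sections 1.7 and 2.4.3]{EG}.
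\begin{itemize}
\item In normal coordinates $y$ at $x$, the blow-ups of $\sH^1|_Z$ converge to $\sH^1|_L$ for a line $L$. We take $L$ to be the $y_3$--axis.
\item $x$ is a Lebesgue point of $v$ with respect to $\sH^1|_Z$.
\item $\int_{B_r(x)\setminus Z}(|b|+|\xi|^2/u)=o(r)$ as $r\to0$.
\end{itemize}
Fix such a point.

\setcounter{step}{0}
\begin{step}
$v(x)=v_3\,\del_{y_3}$ for some $v_3\in\R$.
\end{step}

The blow-ups of the limit in \eqref{Eq_WeakLimit} converge to $v(x)\sH^1|_L$. By the Bianchi identity this measure is divergence-free. Hence $v(x)$ is parallel to $L$.

\begin{step}
For $(s,t)\in Q_r:=[r,2r]\times[-r,r]$ set
\[
  D_{s,t}:=\{y_1^2+y_2^2\leq s^2,\ y_3=t\} \qandq \phi_i(s,t):=\int_{D_{s,t}}*b_i.
\]
Then $\limsup_{i}\fint_{Q_r}|\phi_i-v_3|=o(1)$ as $r\to0$.
\end{step}

Since $*b_i$ is closed, $|\rd\phi_i|(s,t)\lesssim\int_{\del D_{s,t}}|b_i|$. The circles $\del D_{s,t}$ sweep out a closed solid torus $V_r\subset B_{3r}(x)$ at distance $r$ from $L$. Thus
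\[
  \limsup_i\int_{Q_r}|\rd\phi_i|\lesssim\kappa(V_r)=o(r).
\]
By the Poincar\'e inequality, it suffices to compute one weighted mean of $\phi_i$. Let $\chi\geq0$ be smooth, supported in $Q_1$, and of integral one. Set $\zeta(y):=\int_{|(y_1,y_2)|}^\infty\chi(s,y_3)\,\rd s$. Then
\[
  r^{-2}\int_{Q_r}\chi(s/r,t/r)\,\phi_i(s,t)=r^{-1}\int\zeta(y/r)\,(*b_i)\wedge\rd y_3 .
\]
As first $i\to\infty$ and then $r\to0$, this converges to $v_3\int_L\zeta=v_3$.

\begin{step}
$v_3\in\pi\Z$.
\end{step}

Since $\sH^1(Z)<\infty$, the circle $\del D_{s,t}$ misses $Z$ for almost every $(s,t)$. Along such a circle the holonomy $e^{-\ri\phi_i}$ of $A_i$ converges to the holonomy $\hol(s,t)$ of $A$. By the previous step,
\[
  \fint_{Q_r}|\hol-e^{-\ri v_3}|=o(1).
\]

Over $M\setminus Z$, $\varsigma:=2\Lambda^2\Psi/u$ is a unit section of $\Lambda^2E^*\otimes\sL^2$. Write $\nabla_k\Psi=a_k\Psi+\xi_k$ with $a_k$ an endomorphism of $\slS$. In the limit, \eqref{Eq_Maxwell} becomes $\ip{\ri\nabla\Psi}{\Psi}=0$. Hence $\tr a_k=\del_k\log u$, and therefore $|\nabla\varsigma|\lesssim|\xi|/|\Psi|$. The holonomy of $B$ around $\del D_{s,t}$ is $1+O(r^2)$. It follows that
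\[
  |\hol^2-1|\lesssim r^2+\int_{\del D_{s,t}}|\xi|/|\Psi|.
\]
By Cauchy--Schwarz,
\[
  \fint_{Q_r}|\hol^2-1|\lesssim r^2+\Bigl(r^{-1}\int_{B_{3r}(x)\setminus Z}|\xi|^2/u\Bigr)^{1/2}=o(1).
\]
Therefore $e^{2\ri v_3}=1$.
\end{proof}

\section{The H\"older exponent}

Let $\mathscr F$ be the set of those $\lambda\geq\omega$ for which there are solutions of \eqref{Eq_nSW}, points $x_i$ and radii $r_i\to0$ with $\scN_{x_i}(tr_i)\to\lambda$ for every $t>0$. By a diagonal argument $\mathscr F$ is closed. Set
\[
  \lambda_*:=\min\bigl(\mathscr F\cup\{\tfrac12\}\bigr).
\]
In view of Proposition~\ref{Prop_Holder} and the compactness of $C^{0,\gamma'}\hookrightarrow C^{0,\gamma}$ for $\gamma<\gamma'$, the next two results prove Theorem~\ref{Thm_B}\,(4).

\begin{prop}\label{Prop_Decay}
If $0<\gamma<\lambda_*$, then $h_x(s)\lesssim_\gamma(s/r)^{2\gamma}h_x(r)$ whenever $0<s\leq r\leq r_0$ and $s\geq\rho(x)$. In particular, $|\Psi|\lesssim_\gamma\rho^\gamma$.
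\end{prop}

\begin{proof}
There is an $L=L(\gamma)$ such that $\scN_x$ cannot remain in $[\omega,\gamma]$ on an interval $[s,Ls]\subset(0,r_0]$. Otherwise, for $L=i^{2i}$, the pigeonhole principle gives a subinterval $[r_i/i,ir_i]$ on which $\scN_x$ varies by at most $1/i$. This produces an element of $\mathscr F\cap[\omega,\gamma]$, which is impossible.

Thus $\scN_x(t)\geq\gamma$ for $t\geq Ls$. The assertions follow from \eqref{Eq_Growth} and \eqref{Eq_Pointwise}.
\end{proof}

\begin{prop}
If $\lambda_*<\frac12$, then $n\geq3$ and $\lambda_*>\sqrt2-1$.
\end{prop}

\begin{proof}
Choose a sequence realising $\lambda:=\lambda_*\in\mathscr F$. Rescale in normal coordinates at $x_i$ so that $r_i=1$ and $h_0(1)=1$. Let $0<\gamma<\lambda$. In this proof constants may depend on $\gamma$ and on a compact subset of $\R^3$. On such a subset $h_y(1)\sim1$. By \eqref{Eq_Growth}, \eqref{Eq_Pointwise} and Proposition~\ref{Prop_Decay},
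\[
  \min\{\rho_i,1\}^\Lambda\lesssim|\Psi_i|\lesssim\min\{\rho_i,1\}^\gamma.
\]

The argument of Section~\ref{Sec_Convergence} therefore applies. Along a subsequence, $|\Psi_i|$ converges locally uniformly to a non-zero function $|\Psi|$ with zero set $Z$. On the trivial bundle over $\R^3\setminus Z$, the pairs $(A_i,\Psi_i)$ converge smoothly to a pair $(A,\Psi)$ with $\slD_A\Psi=0$. By Corollary~\ref{Cor_Cover}, $Z$ has locally finite length.

Since $\int_t^{2t}\delta_0(r)\,\rd r/r\to0$ for every $t$, \eqref{Eq_Monotone} gives $\nabla_X\Psi=\lambda\Psi$ for the radial vector field $X$. Hence $|\Psi|$ is homogeneous of degree $\lambda$. Consequently $Z$ consists of the origin and the rays through a finite set $P\subset S^2$. Applying $\slD_A$ to $\nabla_X\Psi=\lambda\Psi$ gives $\gamma(F_A(X,\cdot))\Psi=0$, so $F_A(X,\cdot)=0$. Thus, in radial gauge, $A$ is pulled back from $S^2\setminus P$ and $\Psi$ is homogeneous.

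The rescaled $\eps_i$ tend to zero. Otherwise $F_{A_i}=\eps_i^{-2}\mu(\Psi_i)$ would be locally bounded on $\R^3$ along a subsequence. By the Dirac equation in Coulomb gauge, so would $\nabla\Psi_i$. Then $|\Psi|$ would be locally Lipschitz, contradicting $0<\lambda<1$. Hence $\mu(\Psi)=0$.

Finally, let $p\in P$. Since $\rho_i(p)\to0$, Proposition~\ref{Prop_Decay}, Corollary~\ref{Cor_Doubling} and Fatou's lemma give
\[
  \int_{B_s(p)\setminus Z}\bigl(|\Psi|^2+s^2|\nabla\Psi|^2\bigr)\lesssim s^{3+2\gamma}\quad\text{for }s\leq1.
\]
By homogeneity this implies \eqref{Eq_ConeDecay} below. The assertion now follows from Proposition~\ref{Prop_Cones}.
\end{proof}

\appendix
\section{Homogeneous solutions of the limiting equation}\label{App_Cones}

In this appendix, balls and the Laplacian are those of the unit sphere $S^2\subset\R^3$, and $P\subset S^2$ is a finite set. Constants in $O(\cdot)$ may depend on all the data.

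\begin{prop}\label{Prop_Cones}
Let $A$ be a connection on the trivial $\mathrm U(1)$--bundle over $S^2\setminus P$, pulled back to the open cone over $S^2\setminus P$. Let $\Psi$ be a nowhere vanishing $n$--tuple of spinors on this cone, homogeneous of degree $\lambda\in(0,\frac12)$, with $\slD_A\Psi=0$ and $\mu(\Psi)=0$. Suppose that
\begin{equation}\label{Eq_ConeDecay}
  \int_{B_s(p)}\bigl(|\Psi|^2+s^2|\nabla\Psi|^2\bigr)=O(s^{2+2\gamma})\quad\text{for all }p\in P\text{ and }0<\gamma<\lambda.
\end{equation}
Then $n\geq3$, $P=\varnothing$ and $\lambda>\sqrt2-1$.
\end{prop}

The proof is in the spirit of B\"ar's eigenvalue estimate \cite{Bar} and of the quaternionic Pl\"ucker formula \cite{FLPP}. It uses the following standard fact.

\begin{prop}\label{Prop_Potential}
Let $f\geq0$ be smooth on $S^2\setminus P$ and not identically zero. Let $w$ be locally Lipschitz on $S^2\setminus P$ with integrable negative part. Suppose that $-\Delta\log f\geq w$ wherever $f>0$, and that $\int_{B_s(p)}f=O(s^{2+2a_p})$ for $p\in P$. Then
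\[
  \fint_{S^2}w\leq-\sum_{p\in P}a_p.
\]
\end{prop}

\begin{proof}
Locally, $\log f$ is the sum of a subharmonic function and a $C^2$ function. Hence it is locally integrable, and the inequality holds in the sense of distributions on $S^2\setminus P$.

Let $z$ be a conformal coordinate centred at $p$, and let $\phi_p(s)$ be the mean of $\log f$ over $|z|=s$. By Jensen's inequality, $\phi_p(s_p)\leq2a_p\log s_p+O(1)$ along a sequence $s_p\to0$. Fix a small $s_0$. Let $\chi$ vanish for $|z|\leq s_p$, equal one outside the discs $|z|<s_0$, and be linear in $\log|z|$ in between. Then
\[
  \int\chi w\leq2\pi\sum_{p\in P}\frac{\phi_p(s_p)-\phi_p(s_0)}{\log(s_0/s_p)}.
\]
Let $s_p\to0$ and use Fatou's lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop_Cones}]
Hermitian products $(\cdot,\cdot)$ are linear in the first entry. Set $\ell:=\#P$.

\setcounter{step}{0}
\begin{step}
Let $\alpha,\beta$ be sections of a Hermitian bundle with a unitary connection over a domain in $\C$. Suppose that, for a complex function $\varpi$,
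\begin{equation}\label{Eq_Dirac2D}
  \nabla_{\bar z}\alpha=-\varpi\beta \qandq \nabla_z\beta=\bar\varpi\alpha.
\end{equation}
Set $f:=|\alpha|^2+|\beta|^2$ and $\Theta:=[\nabla_z,\nabla_{\bar z}]$. Wherever $f>0$,
\begin{equation}\label{Eq_Log}
\begin{split}
  \del_z\del_{\bar z}\log f
  &=\frac{|\nabla_z\alpha|^2+|\nabla_{\bar z}\beta|^2}f-\frac{|\del_zf|^2}{f^2}-|\varpi|^2-\frac{(\Theta\alpha,\alpha)-(\Theta\beta,\beta)}f\\
  &\geq-|\varpi|^2-\|\Theta\|.
\end{split}
\end{equation}
\end{step}

By \eqref{Eq_Dirac2D}, $\del_zf=(\nabla_z\alpha,\alpha)+(\beta,\nabla_{\bar z}\beta)$ and
\begin{equation}\label{Eq_Second}
\begin{split}
  \nabla_{\bar z}\nabla_z\alpha&=-(\del_z\varpi)\beta-|\varpi|^2\alpha-\Theta\alpha,\\
  \nabla_z\nabla_{\bar z}\beta&=(\overline{\del_z\varpi})\alpha-|\varpi|^2\beta+\Theta\beta.
\end{split}
\end{equation}
The terms involving $\del_z\varpi$ cancel in $\del_{\bar z}\del_zf$. This gives the identity, and the inequality follows by Cauchy--Schwarz.

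\begin{step}
There are functions $V,V'$ on $S^2\setminus P$ with $0\leq V'\leq3V$ such that
\begin{equation}\label{Eq_TwoLogs}
  -\Delta\log|\Psi|^2=1-(\lambda+1)^2+V \qandq -\Delta\log|\xi|^2\geq3-V',
\end{equation}
the latter wherever $\xi\neq0$. If $\xi\equiv0$, then $A$ is flat.
\end{step}

A harmonic spinor which is homogeneous of degree $\lambda$ restricts to an eigenspinor on the sphere with eigenvalue $\lambda+1$. Write the round metric locally as $e^{2\varphi}|\rd z|^2$, so that $-\Delta=4e^{-2\varphi}\del_z\del_{\bar z}$ and $\Delta\varphi=1$. Let $\alpha,\beta$ be the $\C^n$--valued half-spinor components of $e^{\varphi/2}\Psi$. By conformal covariance of the Dirac operator, they satisfy \eqref{Eq_Dirac2D} with $\varpi=\frac12(\lambda+1)e^\varphi$. Here $f=e^\varphi|\Psi|^2$, and $\Theta$ is a real scalar representing the curvature of $A$.

The equation $\mu(\Psi)=0$ says that $|\alpha|^2=|\beta|^2=f/2$ and $(\alpha,\beta)=0$. Differentiating these relations gives
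\[
  \nabla_z\alpha=a\alpha+q\beta+\xi_+ \qandq \nabla_{\bar z}\beta=\bar a\beta-\bar q\alpha+\xi_-.
\]
Here $a=\del_z\log f$, $q$ is a function, and $\xi_\pm$ are sections of $\mathscr N:=\{\alpha,\beta\}^\perp$. We have $|\xi_+|^2+|\xi_-|^2=\frac12e^{3\varphi}|\xi|^2$. Set $\varkappa:=(|\xi_+|^2+|\xi_-|^2)/f$. The identity in \eqref{Eq_Log} becomes
\[
  \del_{\bar z}a=\del_z\del_{\bar z}\log f=|q|^2+\varkappa-\varpi^2 .
\]
This is the first part of \eqref{Eq_TwoLogs}, with $V:=4e^{-2\varphi}(|q|^2+\varkappa)$.

The $\alpha$--component of the first equation in \eqref{Eq_Second} is
\[
  \del_{\bar z}a-|q|^2-2|\xi_+|^2/f=-\varpi^2-\Theta.
\]
Hence
\begin{equation}\label{Eq_Theta}
  \Theta=(|\xi_+|^2-|\xi_-|^2)/f .
\end{equation}
In particular, $|\Theta|\leq\varkappa$, and $A$ is flat if $\xi\equiv0$. The $\mathscr N$--components of \eqref{Eq_Second} are
\[
  \nabla^{\mathscr N}_{\bar z}\xi_+=-q\xi_- \qandq \nabla^{\mathscr N}_z\xi_-=\bar q\xi_+,
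\]
which is again a system of the form \eqref{Eq_Dirac2D}.

For a section $\zeta$ of $\mathscr N$,
\[
  \nabla_{\bar z}\zeta=\nabla_{\bar z}^{\mathscr N}\zeta-\tfrac2f(\zeta,\xi_+)\alpha \qandq
  \nabla_z\zeta=\nabla_z^{\mathscr N}\zeta-\tfrac2f(\zeta,\xi_-)\beta.
\]
Therefore $\Theta^{\mathscr N}=\Theta+\frac2f(\xi_+\xi_+^*-\xi_-\xi_-^*)$, which has norm at most $|\Theta|+2\varkappa$. Applying \eqref{Eq_Log} to $(\xi_+,\xi_-)$ gives the second part of \eqref{Eq_TwoLogs}, with
\[
  V':=4e^{-2\varphi}(|q|^2+2\varkappa+|\Theta|)\leq3V.
\]
The functions $V$, $e^{-2\varphi}\varkappa$ and $e^{-2\varphi}\Theta$ are determined by $|\Psi|$, $|\xi|$ and $F_A$. Hence $V$ and $V'$ do not depend on the coordinate.

\begin{step}
$\fint V\leq\lambda^2+2\lambda-\ell\lambda$. In particular, $\ell\leq2$.
\end{step}

Apply Proposition~\ref{Prop_Potential} to $|\Psi|^2$ with $a_p=\gamma$, and let $\gamma\to\lambda$.

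\begin{step}
$\xi$ does not vanish identically. In particular, $n\geq3$.
\end{step}

Suppose that $\xi\equiv0$, so that $A$ is flat. Choose $v\in P$, or any $v\in S^2$ if $P=\varnothing$, and regard $v$ as a constant vector field on $\R^3$. Then $\Phi:=\nabla_v\Psi$ is harmonic and homogeneous of degree $\lambda-1$. By \eqref{Eq_Log},
\[
  -\Delta\log|\Phi|^2\geq1-\lambda^2\quad\text{wherever }\Phi\neq0.
\]
At $y\in S^2\setminus P$ we have $|\Phi|\leq\lambda|\Psi|+|y-v||\nabla\Psi|$. By \eqref{Eq_ConeDecay}, $|\Phi|^2$ satisfies the growth hypothesis of Proposition~\ref{Prop_Potential} with $a_v=\gamma$, and with $a_p=\gamma-1$ for $p\neq v$.

If $\Phi\not\equiv0$, it follows that $1-\lambda^2$ is at most $0$, $-\lambda$ or $1-2\lambda$, for $\ell=0$, $1$ or $2$ respectively. Each of these is false. Hence $\nabla_v\Psi=0$.

The radial derivative of $\Psi$ vanishes nowhere, so $P=\{v,-v\}$. Identify $v^\perp$ with $\C$. In a local parallel frame, the Dirac equation and homogeneity now give $\Psi=(z^\lambda\alpha_0,\bar z^\lambda\beta_0)$ with constant $\alpha_0,\beta_0$. Since $\mu(\Psi)=0$, we have $|\alpha_0|=|\beta_0|\neq0$. The monodromy of $A$ is a scalar, so $e^{2\pi\ri\lambda}=e^{-2\pi\ri\lambda}$. This contradicts $0<\lambda<\frac12$.

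\begin{step}
$P=\varnothing$ and $\lambda>\sqrt2-1$.
\end{step}

Apply Proposition~\ref{Prop_Potential} to $|\xi|^2$ with $a_p=\gamma-1$, and let $\gamma\to\lambda$. Together with Step 3 this gives
\[
  3-\ell(1-\lambda)\leq\fint V'\leq3\fint V\leq3(\lambda^2+2\lambda-\ell\lambda).
\]
For $\ell=1$ this says $3\lambda^2+2\lambda\geq2$, and for $\ell=2$ it says $3\lambda^2-2\lambda\geq1$. Both fail on $(0,\frac12)$. Hence $\ell=0$ and $(\lambda+1)^2\geq2$.

If equality holds, then $V'=3V$. This means that $q=0$ and $|\xi_+||\xi_-|=0$. Then $\xi_+$ is holomorphic and $\xi_-$ is anti-holomorphic, so exactly one of them vanishes identically. By \eqref{Eq_Theta}, $\int_{S^2}F_A\neq0$. This is impossible on the trivial bundle.
\end{proof}

\begin{remark}\label{Rmk_Open}
To extend Theorem~\ref{Thm_B}\,(4) to all $\gamma<\frac12$ for $n\geq3$, it would suffice to exclude the case $P=\varnothing$ in Proposition~\ref{Prop_Cones}. Any such argument has to use that the bundle is trivial. Indeed, the Dirac operator on $S^2$ twisted by the homogeneous line bundle of degree one has the eigenvalue $\sqrt2$ with multiplicity three. An orthonormal basis of this eigenspace gives a nowhere vanishing $\Psi$ with $\mu(\Psi)=0$ and $\lambda=\sqrt2-1$.
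\end{remark}

\end{document}
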